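\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{notationassumptions}[theorem]{Notation and Assumptions}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\Nm}{\mathbf N}
\DeclareMathOperator{\init}{in}

\begin{document}
\title{On Diophantine sets over function fields with a large field of constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

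\begin{abstract}
We prove a Davis--Putnam--Robinson--Matiyasevich theorem for the constants of a function field of characteristic zero. Let $k$ be a large field of characteristic zero that is neither algebraically closed nor real closed, for example $\Q_p$. Let $K$ be a function field in at least two variables with constant field $k$.\\
1. Every recursively enumerable union of constructible subsets of $k^n$ is Diophantine over $K$. In particular $\Z$, the algebraic numbers of $k$, and algebraic dependence over $\Q$ among constants are Diophantine.\\
2. If $k$ is a $p$-adic field, or has finite transcendence degree, then the subsets of $k^n$ that are Diophantine over $K$ are exactly the projections of such unions.\\
3. The ring of polynomials in $x,y$ whose coefficients are algebraic numbers of $k$ is definable in $k(x,y)$ with a single universal quantifier.
\end{abstract}

\maketitle

\section{Introduction}
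This paper starts from the work of A.~Shlapentokh \cite{Sh}, who defined polynomial rings in many function fields of positive characteristic with one universal quantifier. She also explained why one wants to remove this last quantifier. The theorem of M.~Davis, H.~Putnam, J.~Robinson and Yu.~Matiyasevich (DPRM below) says that the Diophantine subsets of $\N^n$ are exactly the recursively enumerable ones (see \cite{Davis}). By a result of J.~Demeyer \cite{Dem}, an existential definition of polynomials gives the same description of the Diophantine sets over a global function field.

Results of this kind have now appeared for global fields. H.~Pasten and X.~Vidaux \cite{PV} obtained DPRM for global function fields over $\F_q$ with $q\equiv 3 \bmod 4$ (see also \cite{Fp}). After the negative solution of Hilbert's Tenth Problem over $\Q$ announced in \cite{OAI}, M.~Bhargava and A.~Burungale \cite{BB}, among others, gave a Diophantine definition of $\Z$ in $\Q$.

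Much less is known about function fields of characteristic zero. Hilbert's Tenth Problem is undecidable for many of them, but the proofs say little about which sets are Diophantine. There are no $p$-th power equations. Moreover, J.~Koll\'ar \cite{Kol} showed that for many fields $k$ the ring $k[t]$ is \emph{not} Diophantine in $k(t)$. So the first place to look for a DPRM theorem is among sets of functions of bounded degree or, equivalently, among sets of tuples of constants. Since the constant field may be uncountable, we must say what ``recursively enumerable'' means.

\begin{definition}
A set $A\subseteq k^n$ is \emph{listable} if there are a tuple $a\in k^m$ and an algorithm that lists systems
\[
F_1=\dots=F_s=0,\quad G\neq 0\qquad (F_i,G\in\Z[T_1,\dots,T_{n+m}])
\]
such that $c\in A$ if and only if $(c,a)$ satisfies at least one system on the list.
\end{definition}

These are the halting sets of the machines of L.~Blum, M.~Shub and S.~Smale \cite{BSS} over $k$, with equality tests. Recall that $k$ is \emph{large} if every $k$-curve with a smooth rational point has infinitely many rational points \cite{Pop}. Examples are the $p$-adic fields, all other nontrivially valued henselian fields, the pseudo-algebraically closed fields, and the field of totally real numbers. A \emph{function field over $k$} is a finitely generated extension of $k$ in which $k$ is algebraically closed.

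In the following statements $k$ is a large field of characteristic zero that is neither algebraically closed nor real closed, and $K$ is a function field over $k$ of transcendence degree at least two.

\begin{theorem*}
Every listable subset of $k^n$ is Diophantine over $K$. (See Theorem \ref{thm:main}.)
\end{theorem*}

Each set in the next statement is visibly listable.

\begin{corollary*}
The following sets are Diophantine over $K$: the integers; every finitely generated subring or subfield of $k$; the algebraic closure in $k$ of such a subfield; the algebraic integers and the roots of unity of $k$; and the set of tuples in $k^n$ that are algebraically dependent over $\Q$.
\end{corollary*}

Thus there is one system of equations, depending on a parameter $c\in\Q_p$, that is solvable in $\Q_p(x,y)$ exactly when $c$ is an algebraic number. For many constant fields the theorem accounts for all Diophantine sets of constants.

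\begin{theorem*}
Assume also that $k$ is a finite extension of $\Q_p$, or $k=\C((\tau))$, or $k$ has finite transcendence degree over $\Q$. Then a subset of $k^n$ is Diophantine over $K$ if and only if it is the projection of a listable subset of $k^{n+1}$. (See Theorem \ref{thm:class}.)
\end{theorem*}

Both results come from a geometric statement about chains of rational curves.

\begin{theorem*}
If $K$ is the function field of a variety with a smooth $k$-point, then $R$-equivalence on the $k$-points of any projective algebraic set is Diophantine over $K$, uniformly in the coefficients of its equations. (See Theorem \ref{thm:R}.)
\end{theorem*}

Finally we return to polynomials and prove a counterpart of the results of \cite{Sh}.

\begin{theorem*}
Let $k_0$ be the algebraic closure in $k$ of a finitely generated subfield. Then $k_0[x,y]$ has a definition over $k(x,y)$ of the form $\exists\dots\exists\,\forall\,\exists\dots\exists$, with one universally quantified variable. (See Theorem \ref{thm:poly}.)
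\end{theorem*}

These results fall short of a full DPRM theorem for $K$: we do not describe the Diophantine sets of unbounded degree, and we do not remove the universal quantifier from the last theorem. Our method also does not apply to function fields in one variable, or to algebraically closed constant fields. In particular it says nothing about $\C(t)$.

\section{Comparison with Earlier Work and an Outline of the Argument}
\subsection{What was known}
Undecidability of Hilbert's Tenth Problem in characteristic zero was proved by J.~Denef \cite{Denef} for rational function fields over real fields, and by K.~H.~Kim and F.~Roush for $\C(t_1,t_2)$ and for rational function fields over $p$-adic fields, $p$ odd \cite{KR1,KR2}. L.~Moret-Bailly \cite{MB} and K.~Eisentr\"ager \cite{Eis} extended these results to other function fields. All these proofs represent $n\in\Z$ by a multiple $nP$ of a point on an elliptic curve. In some cases, such as $\R(t)$, this gives a Diophantine definition of $\Z$, and hence of its recursively enumerable subsets.

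A definition of $\Z$ does not by itself give a definition of the algebraic numbers. For that, one formula has to evaluate a polynomial of arbitrary degree at an arbitrary constant, so it has to describe a computation of unbounded length with elements of $k$. This is the new step here. We know of no earlier paper in which the algebraic numbers are shown to be Diophantine in a $p$-adic function field.

The closest earlier results over large fields are those of K.~J.~Becher, N.~Daans and P.~Dittmann \cite{BDD} and of Daans \cite{Daans}. They define valuation rings existentially in function fields in one variable, using local--global principles over curves. We take from them the idea of multiplying the input by an existentially quantified constant, which largeness allows us to treat as infinitesimal. We need two variables, and we replace the local--global principle by a computation of a differential. The definition of the constant field that we use is due to J.~Koenigsmann \cite{Koe}.

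\subsection{The tools}
\subsubsection{Sums of norms}
As in \cite{Sh}, we bound the order of a function by using the fact that the order of a norm is divisible by the degree. Let $k'/k$ have degree $N$. A sum of norms from $k'K$, multiplied by monomials in $x,y$ with distinct exponents modulo $N$, has its order in a known set of classes modulo $N$, at every valuation given by an ordering of the monomials.

The difficulty is to show that enough functions are such sums. In two variables there are $N^2$ classes, while a number of norms proportional to $N$ already has more coefficients than the polynomial to be represented. We turn this count into a proof that the sum, viewed as a map between finite-dimensional spaces, has surjective differential at an explicit point. Largeness then lets us move its value in any direction. This is done in Section \ref{sec:norms}.

\subsubsection{Newton polygons}
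Let $X$ be a vector of power series in $x,y$. Each edge of its Newton polygon carries a rational curve in projective space, and consecutive curves meet. The number of edges is not bounded. Nevertheless, finitely many inequalities between orders force all these curves into a given closed set, and fix the two ends of the chain. This defines $R$-equivalence (Section \ref{sec:R}). That a rational map from a surface produces chains of rational curves is classical; see for example \cite{CTS,Kol2}. Conversely, we realize a given chain by gluing polynomials along a polygon, as in O.~Viro's patchworking \cite{Viro}.

\subsubsection{Chains as computations}
Finally we construct a projective set whose only rational curves are lines, with one line for each step of a reversible machine. The machine evaluates the $i$-th integer polynomial at a given tuple of constants. The classical DPRM theorem then takes care of the index $i$ (Section \ref{sec:list}).

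\section{Large Fields and Valuations}
A subset of $K^n$ is \emph{Diophantine over $K$} if it is a projection of the set of $K$-solutions of finitely many polynomial equations with coefficients in $K$. Such sets are closed under finite unions, finite intersections and projections, and the condition $f\ne0$ is Diophantine.

\begin{notationassumptions}\label{not:1}
The following are in force unless we say otherwise.
\begin{itemize}
\item $k$ is large, of characteristic zero, and neither algebraically closed nor real closed.
\item $K$ is the function field of a $k$-variety of dimension $d\geq2$ with a smooth $k$-point. The assumption on the point is removed in Theorem \ref{thm:main}.
\item $x_1,\dots,x_d$ are regular parameters at this point, and $x=x_1$, $y=x_2$. Thus
\[
k(x,y)\subseteq K\subseteq \operatorname{Frac}k[[x_1,\dots,x_d]].
\]
\item $k'=k(\alpha)$ is an extension of $k$ of finite degree $N\geq29$. It exists because $[\bar k:k]$ is infinite by the Artin--Schreier theorem.
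\item $\Nm$ is the norm from $K\otimes_kk'$ to $K$. In a basis of $k'/k$ it is a form of degree $N$ in $N$ variables over $k$, with no nontrivial zero over $k$.
\item If $v$ is a valuation and $X=(X_1,\dots,X_r)$, then $v(X)=\min_iv(X_i)$.
\item $\N=\{0,1,2,\dots\}$.
\end{itemize}
\end{notationassumptions}

\subsection{Consequences of largeness}
We use two facts from \cite[Propositions 1.1 and 1.2]{Pop}. A large field $k$ is existentially closed in $k((\varepsilon))$, and every finite extension of $k$ is large.

\begin{lemma}\label{le:large}\
\begin{enumerate}
\item For $t_1,\dots,t_s\in k$ and $e\geq1$ there is $\delta\in k^\times$ such that every $1+(\delta t_i)^e$ is a square in $k$.
\item Let $\Psi:E\to E'$ be a polynomial map between finite-dimensional $k$-vector spaces whose differential at $u_0\in E$ is surjective. For each $F\in E'$ there are $\varepsilon\in k^\times$ and $u\in E$ with $\Psi(u)=\Psi(u_0)+\varepsilon F$.
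\end{enumerate}
\end{lemma}
\begin{proof}
Both assertions are existential. By Hensel's lemma they hold over a field of Laurent series over $k$, with $\delta$, respectively $\varepsilon$, equal to the variable.
\end{proof}

\begin{lemma}[cf.\ \cite{Koe}]\label{le:const}
The field $k$ is Diophantine over $K$.
\end{lemma}
\begin{proof}
Let $K_i$ be the algebraic closure of $k(x_1,\dots,x_i)$ in $K$, so that $K_0=k$ and $K_d=K$. Let $g$ bound the genera of the one-variable function fields $K_i/K_{i-1}$. The curve $w^2=1+u^{2g+3}$ has genus $g+1$. By the Riemann--Hurwitz formula each of its $K_i$-points is a $K_{i-1}$-point, so all its $K$-points are constant. By Lemma \ref{le:large}(1), every $c\in k$ is a quotient $\delta c/\delta$ of the $u$-coordinates of two points.
\end{proof}

From now on we may therefore let variables in a Diophantine definition range over $k$.

\subsection{Monomial valuations}
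For real $\lambda>0$, give the monomial $x_1^{e_1}\cdots x_d^{e_d}$ the value
\[
(e_d,\dots,e_3,\ e_1+\lambda e_2)\in\Z^{d-2}\times\R,
\]
where the group is ordered lexicographically. We identify $\R$ with $\{0\}\times\R$. The least value of a term of a power series defines a valuation $v_\lambda$ on $\operatorname{Frac}k[[x_1,\dots,x_d]]$, with $v_\lambda(x)=1$ and $v_\lambda(y)=\lambda$. We regard a nonzero vector $X$ of power series as a power series with vector coefficients, and write $\init_\lambda X$ for the sum of its terms of value $v_\lambda(X)$.

\begin{lemma}\label{le:val}\
\begin{enumerate}
\item If $\lambda$ is irrational, then $v_\lambda$ has residue field $k$, and its value group is free on $v_\lambda(x_1),\dots,v_\lambda(x_d)$.
\item For $f\neq0$, the first $d-2$ components of $v_\lambda(f)$ do not depend on $\lambda$, and the last one is continuous in $\lambda$.
\item If $G$ is a form of degree $e$ over $k$ and $v_\lambda(G(X))>e\,v_\lambda(X)$, then $G(\init_\lambda X)=0$.
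\item The terms of $\init_\lambda X$ are finite in number and have distinct exponents of $y$. For $\lambda'$ slightly larger (respectively smaller) than $\lambda$, $\init_{\lambda'}X$ is the one with the least (respectively greatest) exponent of $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
For irrational $\lambda$ distinct monomials have distinct values, which gives (1). Only the terms with the least $(e_d,\dots,e_3)$ can have minimal value. When $\lambda$ stays in a compact subset of $(0,\infty)$, only finitely many of those can. Comparing the finitely many functions $e_1+\lambda e_2$ gives (2) and (4). Finally, $G(\init_\lambda X)$ is the part of $G(X)$ of value $e\,v_\lambda(X)$, which gives (3).
\end{proof}

\section{Using Sums of Norms to Compare Orders}\label{sec:norms}
\subsection{The equations}
\begin{lemma}\label{le:span}
There are pairs $(A_\rho,B_\rho)$, $1\le\rho\le9N$, of cubic forms in $\Z[T_0,T_1,T_2]$ such that the products $A_\rho^iB_\rho^{N-1-i}$, $0\le i\le N-1$, span over $\Q$ all forms of degree $3(N-1)$.
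\end{lemma}
\begin{proof}
The exponents of the cubic monomials are the lattice points of a triangle of side $3$. Cut it into nine triangles of side $1$. For each small triangle, with vertex monomials $m_0,m_1,m_2$, take the $N$ pairs $(m_0,m_1+jm_2)$, $0\le j<N$. By Vandermonde's determinant, the products formed from these pairs span all monomials of degree $N-1$ in $m_0,m_1,m_2$.

Now let $w$ be the exponent of a monomial of degree $3(N-1)$. The point $w/(N-1)$ lies in some small triangle, so $w$ is a combination of its vertices with nonnegative coefficients of sum $N-1$. Two sides of this triangle form a basis of the lattice of integer vectors with coordinate sum zero. Hence the coefficients are integers.
\end{proof}

\begin{notation}\label{not:2}\
\begin{itemize}
\item Since $(N-1)^2\geq27N$, we can choose distinct monomials $\mu_{\rho,l}$, for $1\le\rho\le9N$ and $1\le l\le3$, of the form $x^iy^j$ with $1\le i,j\le N-1$. Put
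\[
c_{\rho,1}=\mu_{\rho,1},\qquad c_{\rho,2}=\mu_{\rho,2}+x^{4N},\qquad c_{\rho,3}=\mu_{\rho,3}+y^{4N}.
\]
\item For a tuple $U=(U_0,(U_{\rho,l}))$ of elements of $K\otimes_kk'$ put
\[
\Phi(U)=\Nm(U_0)+\sum_{\rho,l}c_{\rho,l}\,\Nm(U_{\rho,l}).
\]
\item For $T=(T_0,T_1,T_2)$ let $U^*(T)$ be the tuple with entries
\[
U^*_0=T_0^3+\alpha T_1^3,\qquad U^*_{\rho,l}=A_\rho(T)+\alpha B_\rho(T).
\]
Put $\Theta(T)=\Phi(U^*(T))$. This is a form of degree $3N$ in $T$ with coefficients in $k[x,y]$.
\end{itemize}
\end{notation}

\begin{definition}
For $Y\in K$ and nonzero $X\in K^r$, write $Y\preceq X$ if there are elements $W_{ij}\in K$ $(1\le i\le r,\ 0\le j\le2)$, not all zero, with the following property. Put $T_j=\sum_iX_iW_{ij}$. Then for each pair $(i,j)$ there are $\varepsilon\in k^\times$ and a tuple $U$ such that
\begin{equation}\label{eq:norm}
\Phi(U)=\Theta(T)+\varepsilon\,x\,(YW_{ij})^{3N}.
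\end{equation}
\end{definition}

By Lemma \ref{le:const}, this relation is Diophantine over $K$ for each $r$. Its definition involves $x$ and $y$ only through the polynomials in \eqref{eq:norm}.

\subsection{What the equations imply}
\begin{proposition}\label{prop:sound}
If $Y\preceq X$, then $v_\lambda(Y)\geq v_\lambda(X)-\frac1{3N}$ for all $\lambda\in[\frac12,3]$.
\end{proposition}
\begin{proof}
We may assume that $Y\neq0$ and, by Lemma \ref{le:val}(2), that $\lambda$ is irrational. Write $v=v_\lambda$, and let $\Gamma$ be its value group. We have $v(\mu_{\rho,l})<N(1+\lambda)\le 4N\min(1,\lambda)$, so $v(c_{\rho,l})=v(\mu_{\rho,l})$.

The form $\Nm$ has no nontrivial zero over the residue field $k$. Hence the value of a nonzero norm lies in $N\Gamma$. By Lemma \ref{le:val}(1), the elements $0$, $v(x)$ and $v(\mu_{\rho,l})$ are pairwise distinct modulo $N\Gamma$. So the nonzero summands of $\Phi(U)$ have distinct values, and $v(\Phi(U))$ is never in $v(x)+N\Gamma$.

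Choose $(i,j)$ with $v(W_{ij})$ least, and put $W=W_{ij}$. The last term of \eqref{eq:norm} has value $v(x)+3Nv(YW)\in v(x)+N\Gamma$. If $v(\Theta(T))$ were larger, then $\Phi(U)$ would have this value. Therefore
\[
1+3Nv(Y)+3Nv(W)\ \geq\ v(\Theta(T))\ \geq\ 3Nv(T)\ \geq\ 3Nv(X)+3Nv(W).\qedhere
\]
\end{proof}

\subsection{Solving the equations}
\begin{proposition}\label{prop:complete}
Let $Y\in k(x,y)$, and let $X\in k(x,y)^r$ be nonzero. Suppose that $v(Y)\geq v(X)$ for every discrete valuation $v$ of $k(x,y)$ that is trivial on $k$. Then $Y\preceq X$.
\end{proposition}
\begin{proof}
\emph{Step 1: a surface.} Regard $x,y$ as affine coordinates on $\PP^2_k$. Let $\pi:S\to\PP^2$ be obtained by blowing up the origin, and then further closed points, until $[X_1:\dots:X_r]$ is a morphism on $S$. For a divisor $D'$ on $S$ write $H^q(D')=H^q(S,\OO_S(D'))$, and view $H^0(D')$ inside $k(x,y)$. Let $D=-\min_i\operatorname{div}X_i$, the minimum being taken over the nonzero $X_i$. Then the $X_i$ generate $\OO_S(D)$, and $Y\in H^0(D)$ by hypothesis.

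Let $M$ be $4N$ times the pullback of the line at infinity. Then $1$, $x$ and all $c_{\rho,l}$ lie in $H^0(M)$. Homogenize $c_{\rho,1},c_{\rho,2},c_{\rho,3}$ to degree $4N$ with a variable $z$. Each $\mu_{\rho,l}$ becomes a monomial divisible by $xyz$. At a common zero of the three forms we therefore have $xyz=0$, and then $x^{4N}=y^{4N}=0$. So the origin is their only common zero.

Let $\mathcal I_\rho\subseteq\OO_S(M)$ be the subsheaf generated by $c_{\rho,1},c_{\rho,2},c_{\rho,3}$. Pulling back a high power of the ideal of the origin, we get an effective divisor $\Delta$, supported over the origin, with
\[
\OO_S(M-\Delta)\subseteq\mathcal I_\rho\quad\text{for all }\rho.
\]
The divisor $\Delta$ is disjoint from $M$. We have $R^1\pi_*\OO_S=0$, and $R^2\pi_*$ vanishes on coherent sheaves since the fibers have dimension at most one \cite[V.3.4, III.11.2]{Har}. It follows that
\begin{equation}\label{eq:h1}
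H^1(\Delta,\OO_\Delta)=0.
\end{equation}

\emph{Step 2: choice of the $W_{ij}$.} Let $L$ be a high multiple of an ample divisor. By Serre's theorems \cite[II.5.17, III.5.2]{Har} we may assume that
\begin{enumerate}
\item[(a)] $\OO_S(L-D)$ is generated by global sections;
\item[(b)] $H^1(3L-\Delta)=0$;
\item[(c)] $H^q(M-\Delta+jL)=0$ for all $q,j\geq1$;
\item[(d)] $\sum_lc_{\rho,l}H^0(3L)=H^0(S,\mathcal I_\rho(3L))\supseteq H^0(M-\Delta+3L)$ for all $\rho$.
\end{enumerate}
By (a), the subspace $\sum_iX_iH^0(L-D)$ of $H^0(L)$ has no base point. As $k$ is infinite, it contains sections $T_0,T_1,T_2$ with no common zero on $S$, such that $T_0,T_1$ have no common zero on $\Delta$. Write $T_j=\sum_iX_iW_{ij}$ with $W_{ij}\in H^0(L-D)$. The $W_{ij}$ are not all zero.

Now $\Phi$ restricts to a polynomial map of $k$-vector spaces
\[
\Phi:\bigl(H^0(3L)\otimes_kk'\bigr)^{27N+1}\longrightarrow H^0(M+3NL).
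\]
Its source contains $U^*(T)$, and its target contains every $x(YW_{ij})^{3N}$. By Lemma \ref{le:large}(2), it suffices to prove that the image $I$ of the differential at $U^*(T)$ is the whole target.

\emph{Step 3: the differential.} Let $A,B\in H^0(3L)$, and let $\alpha_1,\dots,\alpha_N$ be the conjugates of $\alpha$. Over $\bar k$ the space $H^0(3L)\otimes_kk'$ becomes a sum of $N$ copies of $H^0(3L)\otimes_k\bar k$. The norm becomes the product of the $N$ components, and $A+\alpha B$ has components $A+\alpha_\nu B$. The $N$ products $\prod_{\nu'\neq\nu}(A+\alpha_{\nu'}B)$ span all forms of degree $N-1$ in $A,B$, by Lagrange interpolation. Hence the differential of $\Nm$ at $A+\alpha B$ has image $\sum_iA^iB^{N-1-i}H^0(3L)$. Consequently $I=I'+I''$, where
\[
I'=\sum_{i}T_0^{3i}T_1^{3(N-1-i)}H^0(3L),\qquad
I''=\sum_{\rho,i}A_\rho(T)^iB_\rho(T)^{N-1-i}\sum_lc_{\rho,l}H^0(3L).
\]

\emph{Step 4: sections vanishing on $\Delta$.} Put $\mathcal F_j=\OO_S(M-\Delta+jL)$. By (d) and Lemma \ref{le:span}, $I''$ contains the product of $H^0(\mathcal F_3)$ with every form of degree $3N-3$ in $T$. Since $T_0,T_1,T_2$ have no common zero, the Koszul complex
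\[
0\to\mathcal F_{j-2}\to\mathcal F_{j-1}^{\oplus3}\to\mathcal F_j^{\oplus3}\to\mathcal F_{j+1}\to0
\]
is exact. For $j\geq3$ we have $H^1(\mathcal F_{j-1})=H^2(\mathcal F_{j-2})=0$ by (c), so $H^0(\mathcal F_{j+1})=\sum_iT_iH^0(\mathcal F_j)$. By induction,
\[
I''\supseteq H^0(M-\Delta+3NL).
\]

\emph{Step 5: restriction to $\Delta$.} Put $\mathcal L=\OO_\Delta(3L)$. It is generated by $T_0^3$ and $T_1^3$, so there are exact sequences
\[
0\to\mathcal L^{j-1}\to(\mathcal L^{j})^{\oplus2}\to\mathcal L^{j+1}\to0.
\]
For $j\geq1$ the sheaf $\mathcal L^{j-1}$ is a quotient of a sum of copies of $\OO_\Delta$. As $\dim\Delta=1$, \eqref{eq:h1} gives $H^1(\mathcal L^{j-1})=0$. By induction, $H^0(\mathcal L^N)$ is spanned by the products of $H^0(\mathcal L)$ with the forms of degree $N-1$ in $T_0^3,T_1^3$. By (b), every section of $\mathcal L$ lifts to $H^0(3L)$. Since $M$ is disjoint from $\Delta$, we conclude that $I'$ maps onto $H^0(\Delta,\OO_\Delta(M+3NL))$.

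So $I$ contains the kernel of the restriction of $H^0(M+3NL)$ to $\Delta$, and maps onto its image. Hence $I=H^0(M+3NL)$.
\end{proof}

\section{Defining $R$-equivalence}\label{sec:R}
Let $Z$ be a closed subset of $\PP^n_k$, possibly singular or reducible. By \emph{$R$-equivalence} on $Z(k)$ we mean the equivalence relation generated by the pairs $(\gamma(0),\gamma(\infty))$, where $\gamma:\PP^1\to Z$ is a morphism over $k$.

\begin{theorem}\label{thm:R}
Let $Z\subseteq\PP^n_k$ be the zero set of forms $G_1,\dots,G_s$ of degree $e\geq1$, and let $p,q\in k^{n+1}\setminus\{0\}$. Then $[p]$ and $[q]$ are $R$-equivalent points of $Z(k)$ if and only if there is a nonzero $X=(X_0,\dots,X_n)\in K^{n+1}$ such that, for all $\nu,i,j$,
\begin{align}
G_\nu(X)&\preceq(xX_l^e,\ yX_l^e)_{0\le l\le n},\label{eq:R1}\\
y\,(p_iX_j-p_jX_i)&\preceq(xX_l,\ y^2X_l)_{0\le l\le n},\label{eq:R2}\\
x^2(q_iX_j-q_jX_i)&\preceq(yX_l,\ x^3X_l)_{0\le l\le n}.\label{eq:R3}
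\end{align}
In particular, for fixed $n,s,e$ this is a Diophantine condition over $K$ on $p$, $q$ and the coefficients of the $G_\nu$.
\end{theorem}
\begin{proof}
Suppose first that $X$ satisfies \eqref{eq:R1}--\eqref{eq:R3}. Proposition \ref{prop:sound} gives
\[
v_\lambda(G_\nu(X))>e\,v_\lambda(X)\quad\text{for all }\lambda\in[\tfrac12,3],
\]
\[
v_{1/2}(p_iX_j-p_jX_i)>v_{1/2}(X),\qquad v_3(q_iX_j-q_jX_i)>v_3(X).
\]
These inequalities are unchanged when $X$ is multiplied by a nonzero scalar, so we may assume that its entries are power series.

Set all variables other than $y$ equal to $1$ in $\init_\lambda X$. By Lemma \ref{le:val}(4) we get a nonzero vector of polynomials in $y$, and thus a morphism $\gamma_\lambda:\PP^1\to\PP^n$. The points $\gamma_\lambda(0)$ and $\gamma_\lambda(\infty)$ are given by the coefficients of the least and the greatest power of $y$. By Lemma \ref{le:val}(3), $\gamma_\lambda$ maps into $Z$ for $\lambda\in[\frac12,3]$, the map $\gamma_{1/2}$ is constant with value $[p]$, and $\gamma_3$ is constant with value $[q]$. By Lemma \ref{le:val}(4), for $\lambda'\neq\lambda$ near $\lambda$ the map $\gamma_{\lambda'}$ is constant with value $\gamma_\lambda(0)$ or $\gamma_\lambda(\infty)$. So the $R$-equivalence class of $\gamma_\lambda(0)$ is a locally constant function on $[\frac12,3]$. Hence it is constant, and $[p]$ is $R$-equivalent to $[q]$.

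Conversely, let $[p]$ and $[q]$ be $R$-equivalent. If $[p]=[q]$, take $X=p$. Then all the left sides vanish and Proposition \ref{prop:complete} applies. Otherwise choose a chain of $r\geq1$ nonconstant curves in $Z$ from $[p]$ to $[q]$. Write the $j$-th curve as a vector
\[
g_j(u)=\sum_{i=0}^{d_j}g_{j,i}u^i,\qquad g_{j,i}\in k^{n+1},\quad g_{j,d_j}\neq0,
\]
of polynomials with no common factor. After scaling we have $g_{j,d_j}=g_{j+1,0}$, while $[g_{1,0}]=[p]$ and $[g_{r,d_r}]=[q]$. Define monomials
\[
u_j=x^{r+j}y^{-r},\qquad m_1=y^{r(d_1+\dots+d_r)},\qquad m_{j+1}=m_ju_j^{d_j},
\]
and put
\[
X^0=g_{1,0}\,m_1+\sum_{j=1}^r\sum_{i=1}^{d_j}g_{j,i}\,m_ju_j^i\ \in k[x,y]^{n+1}.
\]

Give $x,y$ real weights $\xi,\eta\geq0$, not both zero, and let $h(\xi,\eta)$ be the least weight of a term of $X^0$. The weight $(r+j)\xi-r\eta$ of $u_j$ is nondecreasing in $j$, and vanishes for at most one $j$. So the part of $X^0$ of least weight is either $m_jg_j(u_j)$, for a $j$ such that $u_j$ has weight zero, or a single term whose coefficient is an end of one of the curves. In both cases it is a zero of every $G_\nu$. Thus every monomial of $G_\nu(X^0)$ has weight greater than $e\,h(\xi,\eta)$. By compactness and homogeneity there is an integer $\kappa\geq1$ such that all these monomials have weight at least
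\begin{equation}\label{eq:margin}
e\,h(\xi,\eta)+\max(\xi,\eta)/\kappa
\end{equation}
for all $\xi,\eta$. Put $X=X^0(x^\kappa,y^\kappa)$.

We check the hypothesis of Proposition \ref{prop:complete} for \eqref{eq:R1}--\eqref{eq:R3}. Let $v$ be a discrete valuation of $k(x,y)$ trivial on $k$, and put $\xi=v(x)$, $\eta=v(y)$. We must show that
\begin{align*}
v(G_\nu(X))-e\,v(X)&\geq\min(\xi,\eta),\\
v(p_iX_j-p_jX_i)-v(X)&\geq\min(\xi-\eta,\ \eta),\\
v(q_iX_j-q_jX_i)-v(X)&\geq\min(\eta-2\xi,\ \xi).
\end{align*}
The left sides are always nonnegative. If $\min(\xi,\eta)\leq0$, then no right side is positive. So let $\xi,\eta>0$. Then $v(X)=\kappa h(\xi,\eta)$, because the entries of $g_j$ have no common zero in the residue field of $v$. The first inequality now follows from \eqref{eq:margin}.

For the second we may assume $\xi>\eta$. Then $v(u_j)\geq\xi-\eta$ for all $j$. So the first term of $X$ has value $v(X)$, and all its other terms have value at least $v(X)+\xi-\eta$. The first term is a multiple of $p$, so it does not contribute to $p_iX_j-p_jX_i$.

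For the third we may assume $\eta>2\xi$. Then $v(u_j)\leq-(\eta-2\xi)$ for all $j$. The same argument applies to the last term of $X$, which is a multiple of $q$.
\end{proof}

\begin{corollary}\label{cor:closure}
Let $V\subseteq\PP^n_k$ be a closed set such that every morphism $\PP^1\to V$ is constant. Let $\Lambda\subseteq V\times V$ be a closed set containing the diagonal, and let $\sim$ be the equivalence relation on $V(k)$ generated by $\Lambda(k)$. Then $\sim$ is Diophantine over $K$, uniformly in the coefficients of bihomogeneous equations for $\Lambda$.
\end{corollary}
\begin{proof}
Multiplying by monomials, we may assume that the equations of $\Lambda$ have positive degree in each group of variables. Let $Z\subseteq\PP^{2n+1}$ consist of the points $[w:w']$ such that $w$ and $w'$ lie on the affine cone over $V$ and satisfy these equations. Multiplying by monomials again, we can define $Z$ by forms of equal degree. The $k$-points of $Z$ are the points $[w:0]$ and $[0:w]$ with $[w]\in V(k)$, and the points $[w:w']$ with $([w],[w'])\in\Lambda(k)$. Attach to such a point the $\sim$-class of its nonzero component; if there are two, their classes agree.

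Let $[w(u):w'(u)]$ be a morphism $\PP^1\to Z$. By the hypothesis on $V$, each of $w(u)$ and $w'(u)$ is a scalar polynomial times a constant vector. Hence the attached class is the same at all $k$-points of $\PP^1$. So if $[p:0]$ and $[q:0]$ are $R$-equivalent, then $[p]\sim[q]$.

Conversely, if $([p],[q])\in\Lambda(k)$, then $Z$ contains the line from $[p:0]$ to $[0:q]$ and the line from $[0:q]$ to $[q:0]$. Thus $[p]\sim[q]$ if and only if $[p:0]$ and $[q:0]$ are $R$-equivalent on $Z$. Now apply Theorem \ref{thm:R}.
\end{proof}

\section{Defining Listable Sets}\label{sec:list}
\subsection{Evaluating all polynomials with one formula}
\begin{notation}
Fix $n\geq1$ and put $b=2n+3$.
\begin{itemize}
\item Let $\phi_0,\dots,\phi_{b-1}$ be the following permutations of $\Z[T_1^{\pm1},\dots,T_n^{\pm1}]$: the identity $\phi_0$, the two maps $z\mapsto z\pm1$, and the $2n$ maps $z\mapsto T_l^{\pm1}z$.
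\item Define Laurent polynomials $Q_i$, $i\in\N$, by
\[
Q_0=0,\qquad Q_{bi+j}=\phi_j(Q_i)\quad(0\le j<b).
\]
\item For $c\in(k^\times)^n$, let $\phi_j^c$ be the automorphism of $\PP^1$ fixing $\infty$ that is obtained from $\phi_j$ by putting $T=c$.
\end{itemize}
\end{notation}

The set of maps $\phi_j$ is closed under inversion, and the group it generates contains the translation by every monomial. So every Laurent polynomial over $\Z$ occurs in the computable sequence $(Q_i)$.

\begin{proposition}\label{prop:eval}
The set $\{(c,i,z): c\in(k^\times)^n,\ i\in\N,\ z=Q_i(c)\}$ is Diophantine over $K$.
\end{proposition}
\begin{proof}
Fix $c\in(k^\times)^n$. A \emph{state} is a tuple $(\beta;z,i,w)$ with $\beta\in\{*,0,1,\dots,b-1\}$ and $z,i,w\in\PP^1$. For each $j\in\{0,\dots,b-1\}$ we allow the following moves, in both directions:
\begin{align}
(*;z,i,0)&\longleftrightarrow(j;z,i,0),\label{mv:1}\\
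(j;z,i,w)&\longleftrightarrow(j;z,i-1,w+b),\label{mv:2}\\
(j;z,0,w)&\longleftrightarrow(*;\phi^c_j(z),w+j,0).\label{mv:3}
\end{align}

We claim that $(*;z,i,0)$ can be reached from $(*;0,0,0)$ if and only if $i\in\N$ and $z=Q_i(c)$. Let $\Omega$ consist of the states $(*;Q_i(c),i,0)$ with $i\in\N$, and of the states $(j;z,i,w)$ with
\[
i,w\in\Z,\qquad bi+w+j\geq0,\qquad \phi_j^c(z)=Q_{bi+w+j}(c).
\]
In each move, the left state is in $\Omega$ if and only if the right state is. For \eqref{mv:1} this holds because $bi+j\geq0$ is equivalent to $i\geq0$ for integers $i$, and $\phi^c_j$ is injective. For \eqref{mv:2} it holds because $bi+w$ does not change. For \eqref{mv:3} it is immediate. So only states in $\Omega$ can be reached. On the other hand, move \eqref{mv:1}, followed by $i$ moves \eqref{mv:2} and one move \eqref{mv:3}, leads from $(*;Q_i(c),i,0)$ to $(*;Q_{bi+j}(c),bi+j,0)$. The claim follows by induction.

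The space of states contains rational curves, so we pass to a cover. Let $C$ be the projective elliptic curve $t^2=1+u^3$, with the morphism $u:C\to\PP^1$. Let $V$ be the disjoint union of $b+1$ copies of $C^3$, indexed by $\beta$, with a fixed projective embedding. Every morphism $\PP^1\to V$ is constant. For $\delta\in k^\times$, map $V$ to the space of states by
\[
\sigma_\delta(\beta;P_1,P_2,P_3)=\bigl(\beta;\,u(P_1)/\delta,\ u(P_2)/\delta,\ u(P_3)/\delta\bigr).
\]
Let $\Lambda_{c,\delta}\subseteq V\times V$ consist of the pairs whose images are equal or differ by one move. These sets are the fibers of a closed subset of $V\times V\times\mathbb G_m^{n+1}$. So they are defined by bihomogeneous equations whose coefficients are fixed Laurent polynomials in $c$ and $\delta$. Let $\sim_{c,\delta}$ be the equivalence relation generated by $\Lambda_{c,\delta}(k)$. By Corollary \ref{cor:closure}, the following is a Diophantine condition on $(c,i,z)\in(k^\times)^n\times k^2$:
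\[
\exists\,\delta\in k^\times\ \exists\,p,q\in V(k):\quad \sigma_\delta(p)=(*;0,0,0),\quad\sigma_\delta(q)=(*;z,i,0),\quad p\sim_{c,\delta}q.
\]

If it holds, then $i\in\N$ and $z=Q_i(c)$ by the claim. Conversely, suppose that $i\in\N$ and $z=Q_i(c)$. Choose a finite sequence of moves from $(*;0,0,0)$ to $(*;z,i,0)$. It stays in $\Omega$, so its states have finitely many coordinates $t_1,\dots,t_s$, all in $k$. By Lemma \ref{le:large}(1) there is $\delta\in k^\times$ such that each $\delta t_l$ is the $u$-coordinate of a point of $C(k)$. Then the sequence lifts to $V(k)$, and the condition holds.
\end{proof}

\subsection{The main theorem}
In the rest of this section we no longer assume that $K$ has a model with a smooth $k$-point.

\begin{theorem}\label{thm:main}
Let $k$ be a large field of characteristic zero that is neither algebraically closed nor real closed. Let $K$ be a function field over $k$ of transcendence degree at least two. Then every listable set $A\subseteq k^n$ is Diophantine over $K$.
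\end{theorem}
\begin{proof}
Choose a finite extension $k_1/k$ over which a model of $K$ has a smooth rational point. Then $k_1$ is large, and $[\bar k:k_1]$ is infinite. So $k_1$ and $K_1=Kk_1$ satisfy \ref{not:1}. Let $A_1\subseteq k_1^n$ be given by the same list as $A$. Since $k_1\cap K=k$, we have $A=A_1\cap K^n$. If $A_1$ is Diophantine over $K_1$, then writing the equations in a basis of $K_1/K$ shows that $A$ is Diophantine over $K$. So we may assume \ref{not:1}.

The binary form $\Nm(F+\alpha F')$ vanishes on $k^2$ only at the origin. Add its coefficients to the parameter tuple $a$, and let $m$ be the new length of $a$. By using this form repeatedly, we can effectively replace each system on the list by one of the shape $F=0$, $G\neq0$.

Every element of $k$ is a difference of two nonzero elements. Let $(Q_i)$ be the sequence of Laurent polynomials in $2(n+m)$ variables $(T',T'')$. Let $\Sigma\subseteq\N^2$ be the set of pairs $(i,j)$ such that
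\[
Q_i=F(T'-T''),\qquad Q_j=G(T'-T'')
\]
for some system $(F,G)$ on the list. The set $\Sigma$ is recursively enumerable, and $c\in A$ if and only if
\begin{equation}\label{eq:A}
\exists\,c',c''\in(k^\times)^{n+m}\ \exists\,(i,j)\in\Sigma:\quad (c,a)=c'-c'',\quad Q_i(c',c'')=0,\quad Q_j(c',c'')\neq0.
\end{equation}
The set $\N$ is a projection of the set in Proposition \ref{prop:eval}, so it is Diophantine over $K$. By the DPRM theorem \cite{Davis}, so is $\Sigma$. By Proposition \ref{prop:eval} again, \eqref{eq:A} is a Diophantine condition.
\end{proof}

\subsection{Describing all Diophantine sets of constants}
\begin{theorem}\label{thm:class}
Let $k$ and $K$ be as in Theorem \ref{thm:main}. Assume that $k$ is a finite extension of $\Q_p$, or $k=\C((\tau))$, or $k$ has finite transcendence degree over $\Q$. For $A\subseteq k^n$ the following are equivalent.
\begin{enumerate}
\item $A$ is Diophantine over $K$.
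\item There are a finite tuple $a$ from $k$ and a computable sequence of existential formulas $\psi_e$ in the language of rings such that $c\in A$ if and only if $k\models\psi_e(c,a)$ for some $e$.
\item $A$ is the projection of a listable subset of $k^{n+1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem \ref{thm:main} shows that (3) implies (1).

Assume (1), and write $K=k(t_1,\dots,t_d)(\omega)$ with $t_1,\dots,t_d$ a transcendence basis. Only finitely many elements of $k$ occur in the minimal polynomial of $\omega$ and in the equations defining $A$. Call this tuple $a$. Write each unknown in the basis $1,\omega,\omega^2,\dots$, with coordinates that are quotients of polynomials in $t_1,\dots,t_d$ of degree at most $e$. Clearing denominators and comparing coefficients gives an existential formula $\psi_e(c,a)$ over $k$, which can be computed from $e$. Every solution occurs for some $e$, so (2) holds.

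Assume (2). For $c\in k^n$ let $k_c$ be the algebraic closure of $\Q(a,c)$ in $k$. After enlarging $a$, we may assume that every $k_c$ is an elementary subfield of $k$. If the transcendence degree is finite, put a transcendence basis into $a$; then $k_c=k$. If $k$ is $p$-adic, then every relatively algebraically closed subfield is $p$-adically closed of the same rank, and hence elementary \cite[Theorems 3.4 and 5.1]{PR}. If $k=\C((\tau))$, put $\tau$ into $a$. Then $k_c$ is henselian, with the same value group as $k$ and an algebraically closed residue field, so it is elementary by the Ax--Kochen--Ershov theorem \cite{AK}.

So if $\psi_e(c,a)$ holds in $k$, it has witnesses in $k_c$. By the primitive element theorem they lie in $\Q(a,c,\theta)$ for a single $\theta\in k$. Hence they have the form $R_l(a,c,\theta)/R_0(a,c,\theta)$, with integer polynomials $R_l$ and $R_0(a,c,\theta)\neq0$. For given $e$ and $(R_l)$, the statement that these quotients are defined and are witnesses is a quantifier-free condition on $(c,\theta,a)$. Listing these conditions for all $e$ and all $(R_l)$ gives a listable subset of $k^{n+1}$ whose projection is $A$.
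\end{proof}

\section{Defining Polynomial Rings with One Universal Quantifier}
In this section $K=k(x,y)$. For $\mathbf b=(b_1,b_2)\in k^2$, the elements $x'=x-b_1$ and $y'=y-b_2$ are regular parameters at $\mathbf b$. Let $\preceq_{\mathbf b}$ be the relation of Section \ref{sec:norms} formed with $x',y'$ in place of $x,y$. For $f\in K$ and $c\in k$, let $\operatorname{Val}(f,\mathbf b,c)$ be the condition
\[
f-c\ \preceq_{\mathbf b}\ \bigl(x',\ y',\ x'(f-c),\ y'(f-c)\bigr).
\]
It is Diophantine in $(f,\mathbf b,c)$.

\begin{lemma}\label{le:value}
If $f$ is regular at $\mathbf b$, then $\operatorname{Val}(f,\mathbf b,c)$ holds if and only if $f(\mathbf b)=c$.
\end{lemma}
\begin{proof}
If $f(\mathbf b)\neq c$, then for $\lambda=1$ the left side has value $0$ and the right side has value $1$. So the condition fails by Proposition \ref{prop:sound}.

Suppose $f(\mathbf b)=c$, and let $v$ be a discrete valuation trivial on $k$. If $v(x')$ and $v(y')$ are positive, then $v(f-c)\geq\min(v(x'),v(y'))$, because $f-c$ lies in the maximal ideal of the local ring at $\mathbf b$. Otherwise $v(f-c)\geq\min(v(x'(f-c)),v(y'(f-c)))$. So the condition holds by Proposition \ref{prop:complete}.
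\end{proof}

\begin{theorem}\label{thm:poly}
Let $a\in k^m$, and let $k_0$ be the algebraic closure of $\Q(a)$ in $k$. Then $k_0[x,y]$ has a definition with parameters over $k(x,y)$ of the form $\exists\dots\exists\,\forall\,\exists\dots\exists$, with one universally quantified variable. If $k$ has finite transcendence degree, this applies to $k[x,y]$.
\end{theorem}
\begin{proof}
Let $(H_i)$ be a computable enumeration of the integer polynomials in $m+3$ variables. By the primitive element theorem, the elements of $k_0[x,y]$ are exactly the polynomials
\[
H_{i,\zeta,\theta}(x,y)=\zeta\,H_i(x,y,a,\theta),\qquad i\in\N,\quad\zeta,\theta\in k_0.
\]
By Theorem \ref{thm:main}, the sets $\N$ and $k_0$ are Diophantine over $K$, and so is the relation $z=H_{i,\zeta,\theta}(c_1,c_2)$ among constants. Consider the following condition on $f\in K$:
\begin{gather*}
\exists\,i\in\N\ \ \exists\,\zeta,\theta\in k_0\ \ \forall u\in K\ \ \exists\,\mathbf b,\mathbf b',\mathbf c\in k^2:\\
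b_1\neq b_1'\ \wedge\ \operatorname{Val}(u,\mathbf b,c_1+c_2b_1)\ \wedge\ \operatorname{Val}(u,\mathbf b',c_1+c_2b_1')\ \wedge\ \operatorname{Val}\bigl(f,\mathbf c,H_{i,\zeta,\theta}(\mathbf c)\bigr).
\end{gather*}
It has the required form.

Suppose $f=H_{i,\zeta,\theta}$, and let $u\in K$. Choose points $\mathbf b,\mathbf b'$ with $b_1\neq b_1'$ at which $u$ is regular. Solve the equations $c_1+c_2b_1=u(\mathbf b)$ and $c_1+c_2b_1'=u(\mathbf b')$ for $\mathbf c$. By Lemma \ref{le:value} the condition holds.

Conversely, suppose the condition holds, with witnesses $i,\zeta,\theta$. Let $(e_1,e_2)\in k^2$ be a point at which $f$ is regular, and take $u=e_1+e_2x$. By Lemma \ref{le:value}, the first three clauses force $\mathbf c=(e_1,e_2)$, and the last one gives $f(e_1,e_2)=H_{i,\zeta,\theta}(e_1,e_2)$. Such points are Zariski dense, so $f=H_{i,\zeta,\theta}\in k_0[x,y]$.
\end{proof}

\end{document}
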